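\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rdim}{\overline{\operatorname{rdim}}}
\newcommand{\Widim}{\operatorname{Widim}}

\begin{document}
\title{An index formula for the mean dimension of Brody curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

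\begin{abstract}
We prove an exact formula for the mean dimension of the space of Brody curves in an arbitrary projective variety. It equals twice the supremum of the mean degrees of foliations along free stationary entire curves. The main new step is a deformation theory for entire curves along which a bundle is positive only on average.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
Let $X\subset\C P^N$ be a projective variety, possibly singular, and fix a Hermitian metric on $\C P^N$. A holomorphic map $f:\C\to X$ with $|df|\le1$ is a Brody curve. These curves form a compact space $\M(X)$ on which $\C$ acts by translation. Gromov's mean dimension $\dim(\M(X):\C)$ counts their real parameters per unit area \cite{Gr}.

The number of parameters of an unobstructed map from a compact curve is given by an index. Tsukamoto \cite{T1} developed a deformation theory for Brody curves and proposed that the mean dimension should obey a formula of the same kind. For projective space it does. Normalize the Fubini--Study metric by
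\begin{equation}\label{FS}
|df|^2=\frac1{4\pi}\Delta\log(|f_0|^2+\dots+|f_N|^2),
\end{equation}
and let $\rho(\C P^N)$ be the supremum of $\int|df|^2(0)\,d\mu$ over the invariant probability measures $\mu$ on $\M(\C P^N)$. Then \cite{MT,T2,T3}
\begin{equation}\label{PN}
\dim(\M(\C P^N):\C)=2(N+1)\rho(\C P^N).
\end{equation}

This paper proves such a formula for every $X$. The class $c_1(X)$ alone cannot give the answer: a K3 surface containing a rational curve has $c_1=0$ and positive mean dimension. A curve may be able to move only along a family of subvarieties, so we count deformations along foliations.

Let $(\Omega,\mathbb P)$ be a standard probability space with an ergodic measure preserving action of $\C$. An object on $\C$ depending measurably on $\omega\in\Omega$ is \emph{stationary} if translating $\omega$ translates the object. A \emph{stationary curve} in a projective manifold $Y$ is a stationary holomorphic map $g:\C\to Y$ with $\E|dg|^2(0)<\infty$. For a Hermitian vector bundle $\mathcal E$ on $Y$, write $g^*c_1(\mathcal E)=\theta\,dxdy$ and set
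\[\deg g^*\mathcal E:=\E\,\theta(0).\]
Averaging over large discs shows that this does not depend on the metric.

\begin{definition}
A \emph{free datum} $\D=(Y,p,\F,g)$ for $X$ consists of a projective manifold $Y$, a morphism $p:Y\to X$, a locally free subsheaf $\F\subset T_Y$ closed under the Lie bracket, and a stationary curve $g$ in $Y$, such that almost surely:
\begin{enumerate}
\item $p\circ g$ is a Brody curve;
\item $dp$ is injective on $g^*\F$ at some point of $\C$;
\item $g^*\F$ is spanned at some point by holomorphic sections of size $O(e^{-\lambda|z|^2})$, for some $\lambda>0$.
\end{enumerate}
Its \emph{index} is $\ind\D:=2\deg g^*\F$. We allow $\F=0$.
\end{definition}

By Corollary \ref{calc} below, (3) says that every nonzero stationary quotient of $g^*\F$ has positive degree. It is the analogue of ampleness along a compact curve.

\begin{theorem}\label{main}
For every projective variety $X$,
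\[\dim(\M(X):\C)=\sup_{\D}\,\ind\D ,\]
where $\D$ runs over the free data for $X$.
\end{theorem}

\begin{theorem}\label{main2}
The supremum is unchanged if we use only data in which $\F$ is the logarithmic relative tangent bundle of a fibration with rationally connected general fiber. It also equals the supremum of the upper rate distortion dimensions of the ergodic measures on $\M(X)$.
\end{theorem}

Theorem \ref{main} contains (\ref{PN}). Together with Theorem \ref{main2} it also gives other closed formulas, for example the following.

\begin{corollary}\label{cor}
Let $X\to B$ be a $\C P^1$-bundle over a projective manifold without rational curves. Then $\dim(\M(X):\C)=2\sup\deg f^*T_{X/B}$, where $f$ runs over the stationary Brody curves in $X$.
\end{corollary}

We do not evaluate these suprema numerically. In particular we do not decide whether the value $2.460\ldots$ suggested for $\C P^1$ in \cite{T1} is correct.

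\subsection{Remark on earlier work}
The closest work is the recent paper of Liu, Wang and Wu \cite{LWW}. They prove Gromov's conjecture that, for a projective manifold, $\dim(\M(X):\C)>0$ if and only if $X$ contains a rational curve. Their Theorem D attaches to an ergodic measure of positive rate distortion dimension a rationally connected fibration whose vertical degree bounds that dimension from above. Stationary curves of finite mean area and logarithmic tangent bundles are used there.

Our upper bound, Proposition \ref{upper}, is a version of that theorem, and we claim no priority for the existence of the fibration. We give a separate proof because we need it in the precise form of a free datum.

The new result is the matching lower bound, and with it the equality. The deformation theories in \cite{T1,MT} need a curvature which is uniformly positive after a bounded change of metric. In $\C P^N$ this is arranged by gluing in lines \cite{MT}. For a free datum, $g^*\F$ may be negative on arbitrarily large discs and $|dg|$ may be unbounded. We leave the curve unchanged, and work in a weighted $L^\infty$ space whose elements are very small in the bad regions. The weight is a Bergman function.

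\subsection{Remark on the methods}
Several tools are adapted from elsewhere. Lemma \ref{obstacle} is a continuous version of the stabilization of a subcritical divisible sandpile \cite{LMPU}. The rescaling of subharmonic functions follows \cite{ES}, and the use of the sigma function follows \cite{SW}. Theorem \ref{split} is modelled on the Birkhoff--Grothendieck and Oseledets theorems. Proposition \ref{ruelle} extends the Ruelle inequality of \cite{T3}. The algebraicity argument in Section 7 is in the spirit of \cite{BM,Bo}.

\subsection{Organization of the paper}
Section 2 recalls mean dimension. Section 3 deduces the theorems from two propositions. Section 4 prepares the analysis. Section 5 develops the deformation theory and proves the first proposition. Sections 6 and 7 prove the second. Section 8 discusses rational curves and the examples.

\section{Review of mean dimension}

For a compact metric space $(K,\mathbf d)$, $\Widim_\varepsilon(K,\mathbf d)$ is the least dimension of a polyhedron to which $K$ maps continuously with fibers of diameter at most $\varepsilon$. Put $Q_R=[-R,R]^2$. For a square $Q$ let $\mathbf d_Q(f,f')=\sup_Q\dist(f,f')$. Then
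\[\dim(\M(X):\C)=\lim_{\varepsilon\to0}\lim_{R\to\infty}\Widim_\varepsilon(\M(X),\mathbf d_{Q_R})/|Q_R| .\]

\begin{proposition}[{\cite[p.~333]{Gr}, \cite[Appendix]{T1}}]\label{widim}
The unit ball of an $n$-dimensional real normed space has $\Widim_\varepsilon=n$ for $\varepsilon<1$.
\end{proposition}

An invariant measure $\mu$ has a rate distortion function $\mathrm{RD}(\mu,\varepsilon)$ for the metric $\mathbf d_{[0,1]^2}$, and $\rdim(\mu)=\limsup_{\varepsilon\to0}\mathrm{RD}(\mu,\varepsilon)/\log(1/\varepsilon)$. We need only one property \cite[Lemma 2.17]{T4}. If $f$ has law $\mu$, and $\hat f\in\M(X)$ is a function of $f$ with finitely many values such that $\mathbf d_{Q_{R+1}}(f,\hat f)<\varepsilon$, then
\begin{equation}\label{RD}
\mathrm{RD}(\mu,\varepsilon)\le H(\hat f)/|Q_R|,
\end{equation}
where $H$ is the Shannon entropy.

\begin{lemma}\label{crude}
For $R\ge1$, $(\M(X),\mathbf d_{Q_{R+1}})$ has an $e^{-R^2}$-net with at most $e^{CR^4}$ elements.
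\end{lemma}
\begin{proof}
The Laplacian in (\ref{FS}) is bounded. So $f$ has a lift $F$ to $\C^{N+1}$ with $|\log|F||\le CR^2$ on $\{|z|<8R\}$. Truncate its Taylor series in $z/8R$ at degree $C'R^2$, and round the coefficients to precision $e^{-C'R^2}$.
\end{proof}

Hence $\M(X)$ has finite upper metric mean dimension. The variational inequality \cite[Theorem 1.3]{T4} bounds mean dimension by $\sup_\mu\rdim(\mu)$. When the upper metric mean dimension is finite, $\rdim(\mu)$ is at most the average of $\rdim$ over the ergodic components of $\mu$ \cite[Theorem 1.1]{T5}. Therefore
\begin{equation}\label{VP}
\dim(\M(X):\C)\le\sup_{\mu\text{ ergodic}}\rdim(\mu).
\end{equation}

\section{Proof of Theorems \ref{main} and \ref{main2}}

\begin{proposition}\label{lower}
Let $\D$ be a free datum with $|d(p\circ g)|\le c_0<1$, and let $\varepsilon>0$. There is $C$ with the following property. For arbitrarily large squares $Q$ there are a normed space $W$ with $\dim_{\mathbb R}W\ge(\ind\D-\varepsilon)|Q|$ and a continuous map $u\mapsto f_u$ from its unit ball to $\M(X)$ such that
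\[\|u-v\|\le C\,\mathbf d_Q(f_u,f_v).\]
\end{proposition}

\begin{proposition}\label{upper}
Let $\mu$ be an ergodic measure on $\M(X)$, and let $\varepsilon>0$. There is a free datum $\D$ with $\ind\D\ge\rdim(\mu)-2\varepsilon$, in which $g$ is Zariski dense and $\F$ is the logarithmic relative tangent bundle of a fibration.
\end{proposition}

\begin{proof}[Proof of the theorems]
Let $\D$ be a free datum. Replacing $g(z)$ by $g(c_0z)$ multiplies the index by $c_0^2$. The constant in Proposition \ref{lower} is independent of $Q$, so Proposition \ref{widim} gives $\dim(\M(X):\C)\ge c_0^2\ind\D-\varepsilon$. Let $c_0\to1$ and $\varepsilon\to0$. With (\ref{VP}) and Proposition \ref{upper} we obtain
\[\sup_\D\ind\D\le\dim(\M(X):\C)\le\sup_{\mu\text{ ergodic}}\rdim(\mu)\le\sup_\D\ind\D .\]
The last supremum needs only the data of Proposition \ref{upper}. Their general fibers are rationally connected by Proposition \ref{RC}.
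\end{proof}

\section{Analytic preliminaries}

Put $q(z)=\pi|z|^2/2$. We write $D(z,R)$ for discs and $D_R=D(0,R)$. The words ``almost surely'' are usually omitted. Constants $c,C$ do not depend on $\omega$, $z$, $R$, or the small parameter $\tau$. Constants $C_\omega$ may depend on $\omega$ and $\tau$.

We use the ergodic theorem in this form: if $\phi$ is a stationary integrable function or measure, then its rescalings $\phi(R\,\cdot)$ converge weakly to its mean. A holomorphic section $s$ of a line bundle with curvature density $\theta$ satisfies $\Delta\log|s|=2\pi([\operatorname{div}s]-\theta)$. For a square lattice $\Gamma$ of density $\rho$, the Weierstrass sigma function satisfies
\begin{equation}\label{sigma}
|\sigma(z)|\asymp\dist(z,\Gamma)e^{\rho q(z)} .
\end{equation}

\subsection{Gauges}

\begin{lemma}\label{tame}
Let $u\le0$ be stationary, with $u+Cq$ subharmonic and $u\not\equiv-\infty$. Then $\int_{D_R}|u|=o(R^4)$, and $\Delta u$ has mean zero.
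\end{lemma}
\begin{proof}
Put $u_R(z)=u(Rz)/R^2$. The ergodic theorem for the sets $\{u<-M\}$ shows that $u_R\to0$ locally in measure. The functions $u_R+Cq$ are subharmonic and locally uniformly bounded above, so $u_R\to0$ in $L^1_{loc}$. Hence $\Delta u_R\to0$. Apply the ergodic theorem to the positive measure $\Delta(u+Cq)$.
\end{proof}

\begin{lemma}\label{obstacle}
Let $\phi$ be a stationary integrable function, locally bounded in $z$, with $\E\phi(0)>0$. There is a stationary function $w\ge0$ of class $C^1$ with $0\le\phi-\Delta w\le\phi^+$.
\end{lemma}
\begin{proof}
For a disc $D$, let $w_D$ be the least nonnegative function with $\Delta w_D\le\phi$ in $D$. By the theory of the obstacle problem \cite[Chapter IV]{KS}, it lies in $W^{2,s}$ for all $s<\infty$, vanishes on $\partial D$, and satisfies
\[\phi-\Delta w_D=\phi\,1_{\{w_D=0\}}\ge0.\]
It increases with $D$. If $\Delta u=\phi$, then $u-w_{D_R}$ is a decreasing family of subharmonic functions. So $w_{D_R}$ either converges to a function $w$ as required, or tends to $\infty$ everywhere.

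By ergodicity we must exclude that the second case has probability one. In that case $\epsilon_L:=\E[\phi^+(0);\,w_{D_L}(0)=0]\to0$. Green's formula and $w_{D_R}(0)\ge0$ give
\[\int_{D_R}\phi\log\frac R{|z|}\le\int_{\{w_{D_R}=0\}}\phi^+\log\frac R{|z|}.\]
If $|z|<R-L$ and $w_{D_R}(z)=0$, then $w_{D(z,L)}(z)=0$. Take expectations, divide by $\pi R^2/2$, and let $R\to\infty$. We get $\E\phi(0)\le\epsilon_L$ for all $L$, a contradiction.
\end{proof}

A \emph{gauge} is a stationary $C$-Lipschitz function $t:\C\to(0,1]$ such that $\Delta\log t$ is locally bounded and at least $-C$. Products of gauges are gauges. Lemma \ref{tame} applies to $\log t$.

\begin{lemma}\label{gauge}
Let $g$ be a stationary curve in $Y\subset\C P^M$, with $|dg|$ as in (\ref{FS}). Put $L=g^*\cO(1)$ and $\alpha=\deg L$. There is a gauge $t$, called a gauge of $g$, such that:
\begin{enumerate}
\item $|dg|\le C/t$ and $\Delta\log t\ge2\pi|dg|^2-C$, and the norm $t|\cdot|$ on $L$ has bounded curvature.
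\item $L$ has holomorphic frames $e=e_R$ on $D_{3R}$ with $\log(t|e|)=-\alpha q+o(R^2)$ uniformly.
\end{enumerate}
Moreover, let $s$ be a section of a Hermitian vector bundle $\mathcal E$ on $Y$ with $s\circ g\not\equiv0$. Then:
\begin{enumerate}
\item[(3)] $\int_{D_R}|\log|s\circ g||=o(R^4)$. If $\mathcal E$ has rank one, the zeros of $s\circ g$ have density $\deg g^*\mathcal E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{obstacle} to $\phi=2\pi(\alpha+1-|dg|^2)$, and put $t=e^{-w}$. The norm $t|\cdot|$ has curvature $\theta=|dg|^2+\Delta w/2\pi\in[0,\alpha+1]$. So on every disc of radius $2$ there is a frame $e$ with $\psi=\log(t|e|)$ uniformly bounded in $C^1$. Write the homogeneous coordinates of $g$ as $Ge$, so that $|G||e|=1$ and $t=|G|e^\psi$. Then $G$ is bounded, and so is $G'$ on the concentric unit disc. This shows that $t$ is Lipschitz and proves (1).

The function $\theta$ is bounded and has mean $\alpha$, by Lemma \ref{tame}. So the potential of $(\theta-\alpha)1_{D_{3R}}$ for the kernel $\log(|z-\zeta|/R)$ is uniformly $o(R^2)$ on $D_{3R}$. This gives (2).

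For (3), normalize $|s|\le1$. Since $\Delta\log|s\circ g|\ge-C|dg|^2$, Lemma \ref{tame} applies to $\log(t^k|s\circ g|)$ for large $k$. It also applies to $\log t$.
\end{proof}

\begin{lemma}\label{small}
For every gauge $t$ and $\tau>0$ there is an entire function $a\not\equiv0$ with $|a|\le te^{\tau q}$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{obstacle} to $\phi=2\Delta\log t+\pi\tau$. Then $\psi=2\log t+\tau q/2-w$ is continuous and subharmonic. By \cite[Theorem 4.4.4]{Ho} there is an entire $a\not\equiv0$ with $\int|a|^2e^{-2\psi}(1+|z|^2)^{-3}<\infty$. The mean value inequality on $D(z,ct(z))$ gives $|a|\le C_\omega te^{\tau q}$. Divide $a$ by $C_\omega$.
\end{proof}

\begin{lemma}\label{divide}
Let $\phi\ge0$ satisfy $\int_{D_{3R}}|\log\phi|\le C\tau R^4$. Let $v\ge0$, with $\log v+Cq$ subharmonic on $D=D(z,\tau^{1/4}R)\subset D_{3R}$. Then $v(z)\le e^{C'\sqrt\tau R^2}\sup_D\phi v$.
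\end{lemma}
\begin{proof}
Average $\log v=\log(\phi v)-\log\phi$ over $D$.
\end{proof}

For large $R$, the hypothesis on $\phi$ holds for gauges and for the functions $|s\circ g|$ of Lemma \ref{gauge}(3). By the mean value inequality it also holds for $|a|$, if $a\not\equiv0$ is entire and $|a|\le C_\omega e^{C\tau q}$.

\subsection{Slopes}
A \emph{stationary bundle} is a bundle $E=g^*\mathcal E$ as above. A holomorphic section has \emph{decay} $\lambda\in\mathbb R$ if $|s|\le C_\omega e^{-\lambda q}$. Suppose that $E$ has rank one, and that $s\not\equiv0$ has decay $\lambda$ and vanishes on a divisor of density $\delta$. Jensen's formula and the ergodic theorem give
\begin{equation}\label{jensen}
\lambda+\delta\le\deg E .
\end{equation}

\begin{lemma}\label{lift}
Let $V\subset g^*\mathcal E$ be a stationary holomorphic subbundle, generically spanned by sections of some finite decay. Then the corresponding lift $g'$ of $g$ to the Grassmann bundle of $\mathcal E$ is a stationary curve.
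\end{lemma}
\begin{proof}
The curvature of $\det V$ is at most $C|dg|^2-c|dg'|^2$, and $\det V$ has a nonzero section of finite decay. Jensen's formula gives $\int_1^R\rho^{-1}\int_{D_\rho}|dg'|^2\,d\rho=O(R^2)$. By the ergodic theorem, $\E|dg'|^2(0)<\infty$.
\end{proof}

Thus $V$ and $E/V$ are stationary bundles. Taking $V$ spanned by a tuple of sections of a line bundle, we see that rational maps send stationary curves to stationary curves, unless they are undefined along them. By ergodicity $g$ has a Zariski closure which does not depend on $\omega$, and $g$ lifts to a resolution of it. So finitely many stationary bundles always come from one manifold. A \emph{morphism} between them is a map induced by an algebraic bundle map on such a manifold. Morphisms are bounded. Kernels and intersections are always saturated, and are again stationary bundles.

Let $t$ be a gauge which is at most a gauge of $g$. On $D(z,ct(z))$ we have $t\asymp t(z)$ and $|dg|\le C/t(z)$. Hence every holomorphic section satisfies
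\begin{equation}\label{mean}
|s(z)|^2e^{2\lambda q(z)}\le C\int_{D(z,ct(z))}|s|^2t^{-2}e^{2\lambda q}.
\end{equation}

Let $E^\lambda$ be the smallest holomorphic subbundle of $E$ containing all sections of decay greater than $\lambda$. By Lemma \ref{small}, a power of a gauge can be absorbed at the cost of an arbitrarily small loss of decay. So (\ref{mean}) shows that $E^\lambda$ is unchanged if we use $L^2$ norms, with or without powers of gauges. In particular it is determined by Bergman kernels and is measurable. It is stationary, and Lemma \ref{lift} applies to it. For $r=\rk E$ define the \emph{slopes}
\[\lambda_i(E)=\sup\{\lambda:\rk E^\lambda\ge i\}\quad(1\le i\le r),\qquad h(E)=\sum_i\max(\lambda_i(E),0).\]
They are constants. Also $\lambda_1<\infty$, because $\log(t^k|s|)+Cq$ is subharmonic for large $k$.

\begin{lemma}\label{exist}
$\lambda_1(E)\ge\deg E/r$.
\end{lemma}
\begin{proof}
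Let $\lambda<\deg E/r$. Embed $\mathcal E$ as a subbundle of $\cO(k)^{\oplus m}$. Use the notation of Lemma \ref{gauge} and the norm $\|s\|=t^k|s|e^{\lambda q}$. Then $\log\|s\|+Cq$ is subharmonic. It suffices to find a nonzero section with $\int\|s\|^2<\infty$. Suppose there is none.

For a disc $D$ put $b_D=\sum\|s_n\|^2$, where $s_n$ is an orthonormal basis of the $L^2$ holomorphic sections on $D$. The function $z\mapsto b_{D(z,\ell)}(z)$ is stationary, because a translation changes $q$ by a harmonic function. It is bounded for $\ell\ge1$ and decreases to $0$ as $\ell\to\infty$. Hence
\begin{equation}\label{trace}
\int_{D_R}b_{D_{(1+\delta)R}}=o(R^2)\qquad\text{for every }\delta>0 .
\end{equation}

Choose a coordinate projection $\varphi:\mathcal E\to\cO(k)^{\oplus r}$ with $\det\varphi\circ g\not\equiv0$. The zeros of this determinant have density $\beta=rk\alpha-\deg E$. Put $\alpha'=k\alpha-\lambda$, so that $r\alpha'>\beta\ge0$. Fix $\kappa<1$ with $r\kappa^2\alpha'>\beta$, and let $\delta=\tau^{1/4}$ be small.

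Consider the $r$-tuples $P$ of polynomials of degree at most $\kappa^2\alpha'\pi R^2$. The requirement that $Pe^k=\varphi(s)$ for a holomorphic section $s$ on $D_{(1+2\delta)R}$ imposes $(\beta+o(1))\pi(1+2\delta)^2R^2$ linear conditions. So these sections form a space of dimension at least $cR^2$.

Normalize $\max_{|z|=\kappa R}|P|e^{-\alpha'q}=1$. Then $\int_{D_R}\|s\|^2\ge e^{-o(R^2)}$. The maximum principle for $P$ at infinity gives
\[|P|e^{-\alpha'q}\le e^{-c_1R^2}\qquad\text{for }|z|\ge(1+\kappa)R/2,\]
with $c_1>0$ independent of $\delta$. Since $|\det\varphi|\,\|s\|\le C\|\varphi(s)\|$, Lemma \ref{divide} gives $\|s\|\le e^{-c_1R^2/2}$ for $R\le|z|\le(1+\delta)R$, if $\delta$ is small. So each of these sections has at least half of its mass on $D_{(1+\delta)R}$ inside $D_R$. Summing over an orthonormal basis contradicts (\ref{trace}).
\end{proof}

\begin{theorem}\label{split}
The slopes of $E$ are finite and $\sum\lambda_i=\deg E$. For every gauge $t$ and $\tau>0$ there are holomorphic sections $s_i$ of $E$ and $s_i^*$ of $E^*$, and an entire function $a\not\equiv0$, such that
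\[|s_i|\le te^{-(\lambda_i-\tau)q},\qquad|s_i^*|\le te^{(\lambda_i+\tau)q},\qquad s_i^*(s_j)=a\,\delta_{ij}.\]
\end{theorem}
\begin{proof}
The first assertion implies the second. Take generically independent sections $s_i$ with decays close to $\lambda_i$. By Lemma \ref{exist}, $\det E^*$ has a section $s^\circ$ with decay close to $-\deg E$. Let $s_i^*$ be the contraction of $s^\circ$ with the $s_j$, $j\ne i$, with the appropriate sign. Multiply all sections by a function from Lemma \ref{small}.

We have $\sum\lambda_i\le\deg E$, by (\ref{jensen}) for $s_1\wedge\dots\wedge s_r$. We prove the reverse inequality by induction on $r$. If all slopes are equal, it is Lemma \ref{exist}. Otherwise let $V=E^\lambda$ for $\lambda$ slightly less than $\lambda_1$. It has rank $j<r$, and all its slopes equal $\lambda_1$. By induction, $\deg V=j\lambda_1$ and $V$ has sections $s_i,s_i^*,a$ as in the theorem. Take for $t$ a gauge of the Grassmann lift.

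Let $s$ be a section of $E/V$ with decay $\lambda'<\lambda_1$, and let $\tilde s$ be its orthogonal lift. Then $\dbar\tilde s$ takes values in $V$ and $|\dbar\tilde s|\le C|s|/t$. H\"ormander's estimate gives solutions of $\dbar b_i=s_i^*(\dbar\tilde s)$ with $b_ie^{-(\lambda_1-\lambda'+2\tau)q}\in L^2$. The section $a\tilde s-\sum b_is_i$ is holomorphic, projects to $as$, and lies in $L^2$ after multiplication by $e^{(\lambda'-3\tau)q}$. Thus $\lambda_{j+i}(E)\ge\min(\lambda_1,\lambda_i(E/V))$. As $\lambda_{j+i}(E)<\lambda_1$, we get $\lambda_{j+i}(E)\ge\lambda_i(E/V)$. The induction hypothesis for $E/V$ finishes the proof.
\end{proof}

\begin{corollary}\label{calc}
\begin{enumerate}
\item The slopes of $E^*$ are the $-\lambda_i(E)$, and those of $E\otimes E'$ are the $\lambda_i(E)+\lambda_j(E')$. The slopes of $E^\lambda$ are the $\lambda_i>\lambda$, and those of $E/E^\lambda$ are the others. Every quotient of $E$ has slopes at least $\lambda_r(E)$.
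\item A morphism $E\to E'$ maps $E^\lambda$ into $E'^\lambda$. If $V$ is its kernel, then $h(E)\le h(V)+h(E')$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The sections $s_i$ and $s_i^*$, their products and their images give lower bounds for the slopes. For $E^*$, $E\otimes E'$, $E^\lambda$ and $E/E^\lambda$ these bounds add up to the degree, so they are exact.

(2) The first claim is clear. A generically injective morphism $A\to A'$ therefore gives $\lambda_i(A)\le\lambda_i(A')$, and so $\deg A\le h(A')$. Apply this to $E^0\cap V\to V$ and $E^0/(E^0\cap V)\to E'$, and use $h(E)=\deg E^0$.
\end{proof}

\section{Deformation theory}

We prove Proposition \ref{lower}. Put $E=g^*\F$ and $f=p\circ g$. We may assume $r=\rk E\ge1$. The slopes $\lambda_i$ of $E$ are positive. We identify $(0,1)$-forms with sections by means of $d\bar z$.

\subsection{The equation}
We first construct the germ of the holonomy groupoid of $\F$ (cf.\ \cite{De}). For a local frame $v=(v_1,\dots,v_r)$ of $\F$, let $\Phi_v(y,u)$ be the image of $y$ under the time-one flow of $\sum u_iv_i$. Since $\F$ is closed under brackets, variation of constants gives
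\[\partial\Phi_v/\partial u_i=\sum_jA^v_{ij}(y,u)\,v_j(\Phi_v),\qquad A^v(y,0)=I,\]
with $A^v$ holomorphic. Let $v'$ be another frame, and write $\sum u_iv_i=\sum V_jv_j'$. Solve
\[\dot\psi=V(\Phi_{v'}(y,\psi))\,A^{v'}(y,\psi)^{-1},\qquad\psi(0)=0,\]
up to time one. For small $u$ this gives a holomorphic map $\psi(y,u)$ with $\Phi_{v'}(y,\psi(y,u))=\Phi_v(y,u)$. It is the only such map with $\psi(y,0)=0$, because $\Phi_{v'}(y,\cdot)$ is an immersion at $0$ for general $y$.

So the charts glue to a complex manifold $\mathcal G\to Y$ with a zero section and a holomorphic map $\Phi:\mathcal G\to Y$. Over the sets $U_\nu$ of a finite cover of $Y$ we have holomorphic charts $\psi_\nu:\mathcal G|_{U_\nu}\to\F$. Their fiber derivatives along the zero section agree. Take a partition of unity $\chi_\nu$ and put $\ell=\sum\chi_\nu\psi_\nu$. Near the zero section $\ell$ is biholomorphic on each fiber. Set $\mathrm{Exp}=\Phi\circ\ell^{-1}$. Its fiber derivative at zero is the map $\F\to T_Y$.

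For a small continuous section $u$ of $E$, the chain rule shows that $\ell^{-1}(u)$, and hence $\mathrm{Exp}(u):\C\to Y$, is holomorphic if
\begin{equation}\label{eqn}
\dbar u=\mathcal N(u):=\sum_\nu\dbar(\chi_\nu\circ g)\,\psi_\nu(\ell^{-1}u).
\end{equation}
Since $\sum\dbar\chi_\nu=0$, the linear part of $\mathcal N$ vanishes. Thus $\mathcal N(0)=0$ and
\begin{equation}\label{quad}
|\mathcal N(u)-\mathcal N(u')|\le C|dg|\,(|u|+|u'|)\,|u-u'|.
\end{equation}

\subsection{A weighted $L^\infty$-estimate}
Fix $0<\lambda<\lambda_r$ and a gauge $t$ of $g$. Let $\mathcal H$ be the Hilbert space of holomorphic sections of $E$ with $\int|s|^2t^{-2}e^{2\lambda q}<\infty$, and let $e_n$ be an orthonormal basis. Put
\[\mathbf B(z,\zeta)=\sum e_n(z)\otimes e_n(\zeta)^*,\qquad\mathbf B(z)=e^{2\lambda q(z)}\mathbf B(z,z).\]
The endomorphism $\mathbf B(z)$ is stationary, and it is bounded by (\ref{mean}).

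It is also invertible everywhere. Indeed, for small $\tau$ the sections $s_i$ of Theorem \ref{split} belong to $\mathcal H$. So the zeros of $\det\mathbf B$ are zeros of $s_1\wedge\dots\wedge s_r$, and by (\ref{jensen}) they have density at most $r\tau$. A stationary set of density zero is empty.

By the Cauchy--Binet formula, $(\det\mathbf B)^{1/2}$ is $e^{r\lambda q}$ times the norm of an $\ell^2$-valued holomorphic section of $\det E$. Hence $\Delta\log\det\mathbf B\ge-C|dg|^2$. Cauchy's estimate on $D(z,ct(z))$ gives $|\nabla(\det\mathbf B)^{1/2}|\le C/t$. So for large $k$ and small $c$,
\[t_1=c\,t^k(\det\mathbf B)^{1/2}\]
is a gauge, and $|dg|\,\|\mathbf B^{-1}\|^{1/2}\le C/t_1$.

Next consider the entire functions with $\int|a|^2t_1^{-4}e^{-\lambda q}<\infty$. By Lemma \ref{small} this Hilbert space is nonzero. Let $\mathbf b(z,\zeta)$ be its reproducing kernel, and define the stationary weight
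\[w(z)=e^{-\lambda q(z)/2}\,\mathbf b(z,z)^{1/2}.\]
It has only isolated zeros, and $w\le Ct_1$ by the mean value inequality. Let $\mathcal B$ be the Banach space of continuous sections of $E$ with $\|u\|:=\sup|u|/w<\infty$.

\begin{lemma}\label{inverse}
There is a linear right inverse $\mathcal R$ of $\dbar$ such that $|\eta|\le|dg|w^2$ implies $\|\mathcal R\eta\|\le C$. The constant does not depend on $\omega$.
\end{lemma}
\begin{proof}
For $w(\zeta)\ne0$ put
\[K(z,\zeta)=e^{\frac\lambda2\pi\bar\zeta(z-\zeta)}\,\frac{\mathbf b(z,\zeta)}{\mathbf b(\zeta,\zeta)}\,\mathbf B(z,\zeta)\mathbf B(\zeta,\zeta)^{-1}.\]
This is holomorphic in $z$, and $K(\zeta,\zeta)=I$. The Cauchy--Schwarz inequality gives
\[|K(z,\zeta)|\le C\,\frac{w(z)}{w(\zeta)}\,\|\mathbf B(\zeta)^{-1}\|^{1/2}\,e^{-\lambda q(z-\zeta)/2}.\]
Set $\mathcal R\eta(z)=\frac1\pi\int K(z,\zeta)\eta(\zeta)(z-\zeta)^{-1}$, integrated over $\zeta\in\C$. Then $\dbar\mathcal R\eta=\eta$. Since $|dg|\,\|\mathbf B^{-1}\|^{1/2}w\le C$, the integrand is at most $Cw(z)e^{-\lambda q(z-\zeta)/2}/|z-\zeta|$.
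\end{proof}

\subsection{Many holomorphic sections}

\begin{lemma}\label{many}
For $\varepsilon>0$ there is $C$ with the following property. For arbitrarily large squares $Q$ there are $\omega$ and a space $W\subset\mathcal B$ of holomorphic sections with $\dim_\C W\ge(\deg E-\varepsilon)|Q|$ and
\[\|u\|\le C\sup_Q|dp(u)|\qquad(u\in W).\]
We may take $\omega$ in any given set of probability one.
\end{lemma}
\begin{proof}
Fix a small $\kappa\in(0,\lambda_r)$, and let $\tau$ be much smaller.

\emph{Step 1: sections controlled by $w$.} Take $a_0\not\equiv0$ with $|a_0|\le t_1^2e^{\tau q}$, and put $\nu=\lambda/2-\tau$. The function $a_0(z)e^{\nu\pi\bar\zeta z}$ has norm at most $Ce^{\nu q(\zeta)}$ in the scalar Hilbert space. Evaluating it at $\zeta$ gives $|a_0|\le Cwe^{\tau q}$. Multiply the $s_i$ and $a$ of Theorem \ref{split} by $a_0$. Then
\[|s_i|\le Cwe^{-(\lambda_i-2\tau)q},\qquad|s_i^*|\le e^{(\lambda_i+\tau)q},\qquad s_i^*(s_j)=a\,\delta_{ij}.\]

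\emph{Step 2: one block.} Let $\Gamma_i$ be a square lattice of density $\lambda_i-\kappa$, with sigma function $\sigma_i$. For $\gamma\in\Gamma_i$ put
\[L_{i\gamma}(z)=\frac{\sigma_i(z)}{\sigma_i'(\gamma)(z-\gamma)}\,e^{\kappa\pi\bar\gamma(z-\gamma)+\lambda_iq(\gamma)} .\]
The function $L_{i\gamma}e^{-\lambda_iq}$ equals $1$ at $\gamma$ and vanishes on the rest of $\Gamma_i$. By (\ref{sigma}) it is bounded by $Ce^{-\kappa q(z-\gamma)}$. Consider the sections
\[u=\sum_ib_is_i,\qquad b_i=\sum_{\gamma\in\Gamma_i\cap Q_R}c_{i\gamma}L_{i\gamma}.\]
They satisfy
\[|u(z)|\le Cw(z)\max|c_{i\gamma}|\,\exp\big(C\tau R^2-\tfrac\kappa2\dist(z,Q_R)^2\big).\]

Let $J$ be the norm of $\Lambda^r(dp|_\F)$ along $g$. Then $J\not\equiv0$ and $J|u|\le C|dp(u)|$. Since $s_i^*(u)=ab_i$, we get
\[|a|\,J\,|b_i|e^{-\lambda_iq}\le Ce^{\tau q}|dp(u)|.\]
Put $n(u)=\sup_{Q_{(1+\kappa)R}}|dp(u)|$. For large $R$, Lemma \ref{divide} at $\gamma$ gives $|c_{i\gamma}|\le e^{C\sqrt\tau R^2}n(u)$. So we have a space of dimension at least $(\deg E-2r\kappa)|Q_R|$ on which
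\begin{equation}\label{block}
|u(z)|\le w(z)\,n(u)\exp\big(C\sqrt\tau R^2-\tfrac\kappa2\dist(z,Q_R)^2\big).
\end{equation}
The set of $\omega$ for which such a space exists is analytic, hence measurable. Its probability tends to one as $R\to\infty$.

\emph{Step 3: many blocks.} Fix $\tau$ with $C\sqrt\tau<\kappa^3/4$. Then fix a large $R$ for which this probability exceeds $1-\kappa$. Tile a large square $Q$ by translates of $Q_{(1+\kappa)R}$. By stationarity there is $\omega$ for which a fraction at least $1-\kappa$ of the tiles carry the corresponding translate of (\ref{block}). Let $W$ be the sum of these spaces.

Write $u=\sum u_j$, and let $n_j=n_j(u_j)$ be the supremum of $|dp(u_j)|$ on the $j$th tile. By (\ref{block}), $\|u\|\le C_R\max n_j$. On a tile where $n_j$ is largest, the other summands contribute to $|dp(u)|$ at most
\[C\,n_j\sum_{m\in\mathbb Z^2\setminus0}\exp\big(\tfrac14\kappa^3R^2-\tfrac12\kappa^3R^2|m|_\infty^2\big)\le n_j/2 .\]
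Hence the sum is direct, and $\|u\|\le2C_R\sup_Q|dp(u)|$. Finally
\[\dim_\C W\ge(1-\kappa)(1+\kappa)^{-2}(\deg E-2r\kappa)|Q|. \qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{lower}}
Take $\omega$ and $W$ from Lemma \ref{many}, and let $\delta>0$ be small. Let $u\in W$ with $\|u\|\le\delta$. By (\ref{quad}) and Lemma \ref{inverse}, the map $v\mapsto u+\mathcal R\mathcal N(v)$ is a contraction of the ball of radius $2\delta$ in $\mathcal B$. Its fixed point $\tilde u$ solves (\ref{eqn}), and
\[\|(\tilde u-\tilde u')-(u-u')\|\le C\delta\|u-u'\| .\]
Put $f_u=p\circ\mathrm{Exp}(\tilde u):\C\to X$. This map is holomorphic and uniformly $C\delta$-close to $f$. Cauchy's estimate on discs of a fixed radius gives $|df_u|\le c_0+C\delta\le1$. The map $u\mapsto f_u$ is continuous, and
\[\mathbf d_Q(f_u,f_{u'})\ge c\sup_Q|dp(u-u')|-C\delta\|u-u'\|\ge c'\|u-u'\| .\]
None of the constants, including $\delta$, depends on $Q$ or $\omega$. Rescaling the norm of $W$ completes the proof. \qed

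\section{A Ruelle inequality}

\begin{proposition}\label{ruelle}
Let $g$ be a stationary curve in a projective manifold $Y$, and $p:Y\to X$ a morphism. Suppose that $f=p\circ g$ is a Brody curve with law $\mu$. Then $\rdim(\mu)\le2h(g^*T_Y)$.
\end{proposition}

\begin{lemma}\label{sample}
Let $\Gamma$ be a square lattice of density $\rho>\nu$. Let $b$ be a $C^1$ function on $Q_S$ with $|b|\le Ae^{\nu q}$ and $|\dbar b|\le A'e^{\nu q}$. Suppose that $|b|\le A'e^{\nu q}$ on $\Gamma\cap Q_S$. Then for large $\ell$,
\[|b|e^{-\nu q}\le C(A'+Ae^{-(\rho-\nu)\ell^2})\qquad\text{on }Q_{S-\ell},\]
where $C$ depends only on $\Gamma$ and $\nu$.
\end{lemma}
\begin{proof}
Let $\chi$ be a cutoff function for $Q_S$ equal to $1$ on $Q_{S-1}$. Apply the Cauchy--Pompeiu formula at $\zeta\in Q_{S-\ell}\setminus\Gamma$ to $\chi(z)b(z)e^{(\rho-\nu)\pi\bar\zeta(z-\zeta)}/\sigma(z)$. By (\ref{sigma}), $|b(\zeta)|e^{-\nu q(\zeta)}$ is at most $C\dist(\zeta,\Gamma)$ times
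\[\sum_{\gamma\in\Gamma}\frac{A'e^{-(\rho-\nu)q(\gamma-\zeta)}}{|\gamma-\zeta|}+\int\frac{(A'+A|\dbar\chi|)\,e^{-(\rho-\nu)q(z-\zeta)}}{\dist(z,\Gamma)\,|z-\zeta|}.\]
Now use $\dist(\zeta,\Gamma)\le\dist(z,\Gamma)+|z-\zeta|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ruelle}]
Let $Y\subset\C P^M$, and take $L,\alpha,t,e$ from Lemma \ref{gauge}. The tangent spaces to the cone $\hat Y\subset\C^{M+1}$ form a subbundle $E\subset L^{\oplus(M+1)}$, which is an extension of $g^*T_Y$ by $\cO$. So $h(E)\le h:=h(g^*T_Y)$. Let $\lambda_1,\dots,\lambda_n$ be the slopes of $E$.

Fix $0<\eta<1/4$ and an integer $k\ge1$. Put $\delta=\eta/(2k+3)$ and $\theta=e^{-\eta\delta^2R^2}$. Let $\tau$ be small compared with $\eta$ and $\delta$, and let $R$ be large. Let $\Gamma_i$ be a square lattice of density $\max(\lambda_i,0)+\eta$. The total number $m$ of points of the $\Gamma_i$ in $Q_{(1+\eta)R}$ satisfies
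\[m\le(h+n\eta+o(1))(1+\eta)^2|Q_R|.\]

Take $s_i,s_i^*,a$ from Theorem \ref{split} for the gauge $t^3$. Call $\omega$ \emph{typical} if the error in Lemma \ref{gauge}(2) is at most $\tau R^2$, and $t$ and $|a|$ satisfy the hypothesis on $\phi$ in Lemma \ref{divide}. Almost every $\omega$ is typical for all large $R$. For typical $\omega$, write the homogeneous coordinates of $g$ as $Ge$. Then $G:D_{3R}\to\hat Y$ is holomorphic, $|G||e|=1$, and $|\log|G|-\log t-\alpha q|\le\tau R^2$. For $R\le S\le(1+\eta)R$ put $\|v\|_S=\sup_{Q_S}|v|e^{-\alpha q}$.

\emph{Claim. A set of typical maps $G$ of diameter at most $\xi\le\theta$ for $\|\cdot\|_S$ splits into at most $\theta^{-2m(1+\eta)}$ sets of diameter at most $\theta^{1-\eta}\xi$ for $\|\cdot\|_{S-2\delta R}$.}

Fix one member $G$, and use the bundles and sections of its $\omega$. For any member $G_1$ put $v_1=G_1-G$. Split $v_1e=u_1+n_1$, with $u_1\in E$ and $n_1\perp E$. Since $\hat Y\setminus0$ is a smooth cone, $|n_1|\le C|v_1e|^2$. Since $v_1e$ is holomorphic, $|\dbar u_1|\le C|dg||n_1|$. As $|v_1e|\le e^{\tau R^2}\xi/t$ on $Q_S$, we get
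\[t^3|u_1|\le e^{C\tau R^2}\xi,\qquad t^3(|n_1|+|\dbar u_1|)\le e^{C\tau R^2}\xi^2 .\]
The numbers $s_i^*(u_1)e^{-\lambda_iq}$ at the points of $\Gamma_i\cap Q_S$ are at most $e^{C\tau R^2}\xi$ in modulus. Split our set according to these numbers, to precision $\theta\xi$. This gives at most $\theta^{-2m(1+\eta)}$ parts.

Let $G_1,G_2$ lie in one part, and put $b_i=s_i^*(u_1-u_2)$. Lemma \ref{sample} gives $|b_i|e^{-\lambda_iq}\le e^{C\tau R^2}\theta\xi$ on $Q_{S-\delta R}$. We have $a(u_1-u_2)=\sum b_is_i$ and $|a|\le t^6e^{2\tau q}$. Hence
\[|a|\,|G_1-G_2|e^{-\alpha q}\le e^{C\tau R^2}\theta\xi\qquad\text{on }Q_{S-\delta R}.\]
Lemma \ref{divide} removes the factor $|a|$ and proves the claim.

To start the iteration, apply Lemma \ref{sample} to the components of differences of typical maps, with $\nu=\alpha$ and $\rho=\alpha+1$. Recording their normalized lattice values to precision $\theta^2$ splits all typical maps into at most $\theta^{-C_0R^2}$ sets of diameter at most $\theta$ for $\|\cdot\|_{(1+\eta-\delta)R}$. Here $C_0$ depends only on $\alpha$ and $M$. Now apply the claim $k$ times. We obtain at most $\theta^{-C_0R^2-2mk(1+\eta)}$ sets of diameter at most $\theta^{k(1-\eta)}$ for $\|\cdot\|_{(1+2\delta)R}$.

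Two members of one set give Brody curves $f_1,f_2$ whose chordal distance $v$ satisfies $tv\le Ce^{\tau R^2}\theta^{k(1-\eta)}$ on $Q_{(1+2\delta)R}$. The function $\log v+Cq$ is subharmonic. By Lemma \ref{divide},
\[\mathbf d_{Q_{R+1}}(f_1,f_2)<\varepsilon:=\theta^{k(1-2\eta)}.\]

Choose one Brody curve from each set. Their $\varepsilon$-neighborhoods cover a set of $\mu$-measure $1-o(1)$. Since $\varepsilon>e^{-R^2}$, we can code the other curves by Lemma \ref{crude}, at an entropy cost $o(R^4)$. As $R$ varies, $\varepsilon$ takes all small values, and $\log(1/\varepsilon)\asymp R^2$. So (\ref{RD}) gives
\[\rdim(\mu)\le\frac{C_0/4k+2(h+n\eta)(1+\eta)^3}{1-2\eta}.\]
Let $k\to\infty$ and $\eta\to0$.
\end{proof}

\section{Construction of the foliation}

We prove Proposition \ref{upper}. Put $d=\rdim(\mu)/2$. If $d\le\varepsilon$ we take $\F=0$, so assume $d>\varepsilon$.

\subsection{Models}
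A \emph{base} is an ergodic extension $\Omega$ of $(\M(X),\mu)$ together with a stationary curve $b=(b_1,\dots,b_m)$ in $B=(\C P^1)^m$. We allow $m=0$. Its \emph{cost} is $c(b)=h(b^*T_B)=2\sum\deg b_i^*\cO(1)$. Let $f$ be the Brody curve defined by $\omega$.

The stationary meromorphic functions of finite mean energy form a field $\mathbb M$. A \emph{model} is a projective manifold $Y$ with a Zariski dense stationary curve $g$ and a morphism $p:Y\to X$ such that $p\circ g=f$. Composition with $g$ embeds $\C(Y)$ in $\mathbb M$. Every finitely generated subfield containing the affine coordinates of $f$ has a model, on which finitely many given rational maps are morphisms.

Suppose that $Y$ also has a morphism $\beta:Y\to B$ with $\beta\circ g=b$. Put
\[V_Y=\ker(d\beta)\subset g^*T_Y,\qquad P_Y=V_Y^0 .\]
Proposition \ref{ruelle} and Corollary \ref{calc} give
\begin{equation}\label{hP}
h(P_Y)=h(V_Y)\ge d-c(b).
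\end{equation}
Call $Y$ \emph{tight} if the kernel of $dp$ on $V_Y$ has no positive slope. A resolution of the Zariski closure of $(f,b)$ is tight. If $Y,Y'$ are tight, so is every model mapping to both whose field is generated by $\C(Y)$ and $\C(Y')$. Indeed, its kernel maps generically injectively to the sum of their kernels. So the tight models form a directed system, and $Y'\to Y$ maps $P_{Y'}$ into $P_Y$. Let $\K\subset\mathbb M$ be the union of their function fields, and put
\[r(b)=\min_{Y\text{ tight}}\rk dp(P_Y).\]

\begin{lemma}\label{gauss}
Let $Y$ be tight. Let $Y'$ be a resolution of the Zariski closure of the lift of $g$ defined by $P_Y$ in the Grassmann bundle of $T_Y$. Then $Y'$ is tight. If a rational $1$-form $\vartheta$ on $Y$ vanishes on $P_Y$, then $d\vartheta$ vanishes on $P_{Y'}$.
\end{lemma}
\begin{proof}
The image of $Y'$ consists of planes killed by $d\beta$. So the kernel of $g^*T_{Y'}\to g^*T_Y$ maps generically injectively to $\mathrm{Hom}(P_Y,V_Y/P_Y)$, whose slopes are negative. By Corollary \ref{calc}(2), $Y'$ is tight.

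Let $\mathcal S$ be the tautological bundle on the Grassmann bundle, and let $\mathcal C$ be the bundle of tangent vectors projecting into $\mathcal S$. The Lie bracket defines a bundle map $\Theta:\Lambda^2\mathcal C\to T_Y/\mathcal S$. Now $P_{Y'}$ maps into $\mathcal C$. On $P_{Y'}$ we have $d\vartheta=-\langle\vartheta,\Theta\rangle$ for every $\vartheta$ as in the statement. Taking for $\vartheta$ the differentials of the coordinates of $B$, we see that $\Theta$ induces a morphism $\Lambda^2P_{Y'}\to V_Y/P_Y$. The source has positive slopes and the target has none. So this morphism is zero.
\end{proof}

In particular each $P_Y$ is defined over $\K$.

\begin{lemma}\label{field}
Suppose $c(b)<d$, and put $r=r(b)$. Then $r\ge1$. There are affine coordinates $x_1,\dots,x_r$ of $f$, and a field $\K'\subset\K$ containing all affine coordinates of $f$, with commuting $\C$-derivations $\partial_1,\dots,\partial_r$ such that $\partial_ix_j=\delta_{ij}$. They have the following property.

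Let $Z$ be a model with $\C(Z)\subset\K'$, and let $S_Z\subset g^*T_Z$ be the subbundle generically spanned by the $\partial_i$. Then $P_Y$ maps generically onto $S_Z$ for all sufficiently large tight $Y$, and $\deg S_Z\ge d-c(b)$.
\end{lemma}
\begin{proof}
If $r=0$, tightness gives $P_Y=0$ for some $Y$, contrary to (\ref{hP}).

Let $\mathcal A$ be the space of K\"ahler differentials of $\K/\C$. Let $\mathcal I$ be the subspace of forms vanishing on $P_Y$ for all large $Y$. Lemma \ref{gauss} gives $d\mathcal I\subset\mathcal I\wedge\mathcal A$. The differentials of the coordinates of $f$ span an $r$-dimensional subspace of $\mathcal A/\mathcal I$. Choose a basis $dx_1,\dots,dx_r$ of it.

Let $\K'$ consist of the $\phi\in\K$ for which $d\phi\equiv\sum\phi_i\,dx_i\pmod{\mathcal I}$ with some $\phi_i\in\K$. Put $\partial_i\phi=\phi_i$. Differentiating gives $\sum d\phi_i\wedge dx_i=0$ in $\Lambda^2(\mathcal A/\mathcal I)$. By Cartan's lemma, $\phi_i\in\K'$ and $\partial_j\phi_i=\partial_i\phi_j$.

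For large $Y$ these congruences hold on $P_Y$ for a set of generators of $\C(Z)$, and the $dx_i$ are independent on $P_Y$. So $P_Y$ maps generically onto $S_Z$. In particular $S_Z$ has positive slopes. The kernel of $P_Y\to S_Z$ is killed by $dp$, so it has no positive slope. Hence $\deg S_Z=h(S_Z)\ge h(P_Y)\ge d-c(b)$.
\end{proof}

\subsection{Uniform positivity}
Among the bases of cost less than $\varepsilon$, fix one for which $r=r(b)$ is smallest. Choose $\eta>0$ with $c(b)+24(r+2)\eta<\varepsilon$.

\begin{lemma}\label{uniform}
For every model $Z$ with $\C(Z)\subset\K'$, all slopes of $S_Z$ exceed $\eta$.
\end{lemma}
\begin{proof}
Suppose that $U=S_Z/S_Z^\eta$ has rank $\rho\ge1$. Then $\deg U\le\rho\eta$. We construct a base with smaller $r$.

Let $\Gamma$ be a uniformly random translate of a square lattice with density in $(2\eta,3\eta)$, independent of $\omega$. The product system is ergodic for all but countably many choices of the density. Slopes are defined pathwise, so they are unchanged by this extension. Choose $M$ such that
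\[\Gamma'=\{\gamma\in\Gamma:\max_i|x_i(\gamma)|\le M\}\]
has density greater than $\eta$. Add to the base the functions
\[y_0=\sum_\Gamma\frac1{(z-\gamma)^3},\qquad y_\infty=\sum_\Gamma\frac1{(z-\gamma)^4},\qquad y_i=\sum_{\Gamma'}\frac{x_i(\gamma)}{(z-\gamma)^3}\quad(1\le i\le r).\]
By Jensen's formula, the degree of each is the density of its poles, which is at most $12\eta$. So the new cost is less than $\varepsilon$. The functions
\[\phi_i=(x_i-y_i/y_0)\,y_\infty/y_0\]
are finite on $\Gamma'$, whereas $y_\infty/y_0$ has a pole at each point of $\Gamma'$.

Take a tight $Y$ such that $P_Y$ maps to $S_Z$. Let $Y^\sharp\to Y$ be a model of the field generated by $\C(Y)$ and the new functions, on which these functions and the $\phi_i$ are morphisms to $\C P^1$. It is tight for the new base, and $P_{Y^\sharp}$ maps to $S_Z$.

Let $\xi$ be a holomorphic section of $P_{Y^\sharp}$. Then $d\phi_i(\xi)=(y_\infty/y_0)\,dx_i(\xi)$ is holomorphic at the points of $\Gamma'$. So $dx_i(\xi)=0$ on $\Gamma'$. The $dx_i$ form a coframe of $S_Z$ outside a discrete set which is independent of $\Gamma$, and which $\Gamma$ therefore misses. Hence the image of $\xi$ in $S_Z$ vanishes on $\Gamma'$.

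If $P_{Y^\sharp}\to S_Z$ were generically onto, $\det U$ would have a nonzero bounded section vanishing to order $\rho$ on $\Gamma'$. This contradicts (\ref{jensen}). So $\rk dp(P_{Y^\sharp})<r$, contrary to the choice of the base.
\end{proof}

\subsection{Algebraicity}
Let $\K_0\subset\K'$ be the field of constants of the $\partial_i$. Let $Z_1$ be a model of the field of $f$.

\begin{lemma}\label{alg}
$\C(Z_1)$ is algebraic over $\K_0(x_1,\dots,x_r)$.
\end{lemma}
\begin{proof}
The subspace $S_{Z_k}$ is defined over $\K'$. So we can choose inductively models $Z_{k+1}\to Z_k$ with $\C(Z_{k+1})\subset\K'$, and subbundles $\mathcal S_k$ of the pullback of $T_{Z_k}$ to $Z_{k+1}$, such that $g^*\mathcal S_k=S_{Z_k}$. A local section of $\mathcal S_k$ is a $\K'$-linear combination of the $\partial_i$. It maps the local ring of $Z_k$ into the local ring of $Z_{k+1}$.

Let $\mathcal L$ be very ample on $Z_1$. Suppose that $s_1,\dots,s_n\in H^0(Z_1,\mathcal L^m)$ are linearly independent over $\K_0$, in a rational trivialization. Let $R_j\subset\K'^n$ be spanned by the derivatives of $(s_1,\dots,s_n)$ of order at most $j$. Put $n_j=\dim R_j$ and $n_{-1}=0$. By the Wronskian criterion, $n_J=n$ for some $J$. Since the $\partial_i$ commute, $n_j\le\binom{j+r}r$.

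Consider rows $v_j\cdots v_1(s_1,\dots,s_n)$, with $v_k$ a local section of $\mathcal S_k$. They are regular on $Z_{J+1}$. Modulo $R_{j-1}$ they are multilinear in the $v_k$, and they transform as sections of $\mathcal L^m$. So the determinant of $n_j-n_{j-1}$ rows of each order $j$ defines a nonzero regular section over $Z_{J+1}$ of
\[\mathcal L^{mn}\otimes\bigotimes_{j\le J}(\mathcal S_1^*\otimes\dots\otimes\mathcal S_j^*)^{\otimes(n_j-n_{j-1})}.\]
Its pullback by $g$ is nonzero and bounded, so the largest slope of the pulled-back bundle is nonnegative. By Lemma \ref{uniform} and Corollary \ref{calc},
\[mn\deg g^*\mathcal L\ge\eta\sum_jj(n_j-n_{j-1})=\eta\sum_{j\ge0}(n-n_j)\ge c\,n^{1+1/r}\qquad(n\ge2).\]
Thus $n\le Cm^r$, and the field generated by $\C(Z_1)$ over $\K_0$ has transcendence degree at most $r$. The $x_i$ are algebraically independent over $\K_0$, since $\partial_ix_j=\delta_{ij}$.
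\end{proof}

Choose a finitely generated $F_0\subset\K_0$ such that $F=F_0\cdot\C(Z_1)$ is algebraic over $F_0(x_1,\dots,x_r)$. Replace $F_0$ by its algebraic closure in $F$, which still consists of constants. Then the $\partial_i$ form a basis of the derivations of $F/F_0$.

\subsection{The logarithmic model}
By toroidalization \cite[Theorem 2.1 and Proposition 3.1]{AK}, the extension $F/F_0$ is realized by a toroidal morphism $\beta':Y\to B'$ of projective manifolds, where $Y$ is a model. Here $B'$ carries a simple normal crossing divisor $D'$, and $D=\beta'^{-1}(D')_{\rm red}$ has simple normal crossings. The map $T_Y(-\log D)\to\beta'^*T_{B'}(-\log D')$ is surjective. Its kernel $\F$ is locally free and closed under brackets. Generically $g^*\F=S_Y$, so $dp$ is generically injective on $g^*\F$. It remains to compare degrees.

Let $I_i$ be the ideals of the components of $D$. Let $Y_k\to Y$ be a birational model on which all ideals $I_i^a+I_j^{a'}$ with $a,a'\le k$ become invertible. Let $\Sigma_k$ be the part of the divisor $g^*D$ where the multiplicity exceeds $k$. Its density $\delta_k$ tends to $0$, by Lemma \ref{gauge}(3). We claim that the meromorphic isomorphism $S_{Y_k}\dashrightarrow g^*\F$ has poles bounded by $\Sigma_k$.

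Let $\xi$ be a local holomorphic section of $S_{Y_k}$ at $z_0$. As a section of $g^*T_Y(-\log D)$, it has a pole of order at most the multiplicity of $g^*D$. So assume $z_0\notin\Sigma_k$. Let $\zeta_i$ be local equations of the components of $D$ through $g(z_0)$, and let $1\le o_i\le k$ be their orders along $g$. Each $\zeta_i^{o_j}/\zeta_j^{o_i}$ is a unit on $Y_k$ at the point of the lifted curve. So the functions $\xi(\log\zeta_i)/o_i$ all have the same polar part. A local equation of $D'$ pulls back to a unit times $\prod\zeta_i^{m_i}$ with all $m_i\ge1$, and it is killed by $\xi$. Hence this polar part is zero. So $\xi$ is a holomorphic section of $g^*\F$, which proves the claim.

Let $U$ be a stationary quotient of $g^*\F$ of rank $\rho$, and let $U_k$ be the corresponding quotient of $S_{Y_k}$. The rational map $\det U_k\dashrightarrow\det U$ has poles bounded by $\rho\Sigma_k$. By Lemma \ref{gauge}(3),
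\[\deg U\ge\deg U_k-\rho\delta_k .\]
Let $k\to\infty$. Taking $U=g^*\F$ gives $\deg g^*\F\ge d-\varepsilon$, by Lemma \ref{field}. Taking $U=g^*\F/(g^*\F)^0$ gives $0\ge\deg U\ge\rho\eta$, by Lemma \ref{uniform}. So this last quotient is zero, and $(Y,p,\F,g)$ is a free datum. Its index is at least $\rdim(\mu)-2\varepsilon$. This proves Proposition \ref{upper}. \qed

\section{Remark on rational curves and Gromov's conjecture}

\begin{proposition}\label{RC}
Let $\D$ be a free datum with $g$ Zariski dense. Then the general leaf of $\F$ is algebraic, with rationally connected closure.
\end{proposition}
\begin{proof}
We may assume $\F\ne0$. The number $\deg g^*\mathcal L$ depends only on $c_1(\mathcal L)$, and it is nonnegative for effective $\mathcal L$. By \cite{BDPP} it is the intersection number with a movable class. Let $\mathcal U$ be a torsion-free quotient of rank $\rho\ge1$ of the saturation of $\F$. The nonzero map $\Lambda^\rho\F\to\det\mathcal U$ and (\ref{jensen}) give $\deg g^*\det\mathcal U\ge\rho\,\lambda_r(g^*\F)>0$. A foliation with positive minimal slope for a movable class is algebraic, with rationally connected leaf closures \cite[Theorem 1.1]{CP}.
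\end{proof}

If $\dim(\M(X):\C)>0$, Theorem \ref{main2} thus gives a rationally connected variety of positive dimension mapping generically finitely onto its image in $X$. Conversely, a rational curve in $X$ and a rescaled elliptic function give a free datum of positive index. This recovers Gromov's conjecture, proved in \cite{LWW}.

For $X=\C P^N$ and a nonconstant stationary Brody curve $f$, the bundle $f^*T_X$ is a quotient of $f^*\cO(1)^{\oplus(N+1)}$. So it has positive slopes, and $(X,\mathrm{id},T_X,f)$ is a free datum of index $2(N+1)\E|df|^2(0)$. By Corollary \ref{calc}, no datum with $p\circ g=f$ has larger index. This gives (\ref{PN}), without any gluing of curves.

\begin{proof}[Proof of Corollary \ref{cor}]
If $\deg f^*T_{X/B}>0$, then $(X,\mathrm{id},T_{X/B},f)$ is a free datum, by Theorem \ref{split}. Conversely, take a datum as in Theorem \ref{main2}, with $\F\ne0$. Its rationally connected fibers map to points of $B$. So $dp$ maps $g^*\F$ generically injectively to $f^*T_{X/B}$, where $f=p\circ g$. Hence $\F$ has rank one and $\deg g^*\F\le\deg f^*T_{X/B}$.
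\end{proof}

\begin{thebibliography}{LMPU}
\bibitem[AK]{AK} D. Abramovich, K. Karu, Weak semistable reduction in characteristic 0, Invent. Math. 139 (2000).
\bibitem[BM]{BM} F. Bogomolov, M. McQuillan, Rational curves on foliated varieties, in: Foliation Theory in Algebraic Geometry, Springer, 2016.
\bibitem[Bo]{Bo} J.-B. Bost, Algebraic leaves of algebraic foliations over number fields, Publ. Math. IH\'ES 93 (2001).
\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013).
\bibitem[CP]{CP} F. Campana, M. P\u aun, Foliations with positive slopes and birational stability of orbifold cotangent bundles, Publ. Math. IH\'ES 129 (2019).
\bibitem[De]{De} C. Debord, Holonomy groupoids of singular foliations, J. Differential Geom. 58 (2001).
\bibitem[ES]{ES} A. Eremenko, M. Sodin, The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory, St. Petersburg Math. J. 3 (1992).
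\bibitem[Gr]{Gr} M. Gromov, Topological invariants of dynamical systems and spaces of holomorphic maps: I, Math. Phys. Anal. Geom. 2 (1999).
\bibitem[Ho]{Ho} L. H\"ormander, An Introduction to Complex Analysis in Several Variables, 3rd ed., North-Holland, 1990.
\bibitem[KS]{KS} D. Kinderlehrer, G. Stampacchia, An Introduction to Variational Inequalities and Their Applications, Academic Press, 1980.
\bibitem[LMPU]{LMPU} L. Levine, M. Murugan, Y. Peres, B. Ugurcan, The divisible sandpile at critical density, Ann. Henri Poincar\'e 17 (2016).
\bibitem[LWW]{LWW} C. Liu, C. Wang, W. Wu, Mean dimension of Brody curves and the geometry of rational curves, arXiv:2612.29364.
\bibitem[MT]{MT} S. Matsuo, M. Tsukamoto, Brody curves and mean dimension, J. Amer. Math. Soc. 28 (2015).
\bibitem[SW]{SW} K. Seip, R. Wallst\'en, Density theorems for sampling and interpolation in the Bargmann--Fock space II, J. Reine Angew. Math. 429 (1992).
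\bibitem[T1]{T1} M. Tsukamoto, Deformation of Brody curves and mean dimension, arXiv:0712.0266.
\bibitem[T2]{T2} M. Tsukamoto, Mean dimension of the dynamical system of Brody curves, Invent. Math. 211 (2018).
\bibitem[T3]{T3} M. Tsukamoto, Rate distortion dimension of random Brody curves, arXiv:2403.11442.
\bibitem[T4]{T4} M. Tsukamoto, Variational principle for mean dimension with potential of $\mathbb R^d$-actions: I, preprint, 2023.
\bibitem[T5]{T5} M. Tsukamoto, Rate distortion dimension and ergodic decomposition for $\mathbb R^d$-actions, arXiv:2503.06851.
\end{thebibliography}

\end{document}
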